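\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}

\title{The Titchmarsh Divisor Problem in Short Intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Linnik proved an asymptotic formula for the sum of $\tau(p-1)$ over primes $p\le x$. For an interval of length $x^\theta$ with $\theta<1$, the same problem involves moduli that exceed, by a power of $x$, those covered directly by the Generalized Riemann Hypothesis. We prove unconditionally that the asymptotic formula, with its secondary term, holds in every interval $(x,x+x^\theta]$ when $\theta>\frac{12}{13}$. It holds in almost all such intervals when $\theta>\frac56$, and the leading term is correct in almost all such intervals when $\theta>\frac45$.
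\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
The Titchmarsh divisor problem asks for the average number of divisors of $p-1$ as $p$ runs over the primes. Titchmarsh \cite{Tit} found the answer under the Generalized Riemann Hypothesis (GRH), and Linnik \cite{Lin} removed the hypothesis with his dispersion method. Rodriquez \cite{Rod} and Halberstam \cite{Hal} later derived the result from the Bombieri--Vinogradov theorem. Fouvry \cite{Fou} and Bombieri, Friedlander and Iwaniec \cite{BFI} showed that for every $B>0$,
\begin{equation}\label{long}
\sum_{p\le x}\tau(p-1)=C_1x+C_2\operatorname{li}(x)+O\Big(\frac{x}{(\log x)^B}\Big),
\end{equation}
where
\[
C_1=\frac{\zeta(2)\zeta(3)}{\zeta(6)}\quad\text{and}\quad C_2=2C_1\Big(\gamma-\sum_p\frac{\log p}{p^2-p+1}\Big).
\]
Under GRH, Drappeau \cite{Dra} improved the error term to $O(x^{1-\delta})$ for a small unspecified $\delta>0$. For uniformity in the shift and for other arithmetic functions, see Assing--Blomer--Li \cite{ABL}, Drappeau--Topacogullari \cite{DT} and Pitt \cite{Pit}. The recent preprints of Hu--L\"u--Wang--Wu \cite{HLWW} and Hughes \cite{Hug} treat the higher divisor functions over long intervals.

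The prime number theorem holds in $(x,x+x^\theta]$ for $\theta>\frac7{12}$ by Huxley \cite{Hux}, and for $\theta>\frac{17}{30}$ by Guth and Maynard \cite{GM}. One expects \eqref{long} to localize in the same way. The difficulty is that opening $\tau(p-1)$ produces moduli up to $x^{1/2}$, however short the interval is. The Bombieri--Vinogradov theorem in short intervals \cite{HI,PPS} stops at $x^{\theta-1/2}$, as does a direct use of GRH. Such moduli account for only a proportion $2\theta-1$ of the main term, so the argument of Rodriquez and Halberstam fails for every fixed $\theta<1$. Sieve methods still give lower bounds in related questions, as in the work of Matom\"aki \cite{Mat} on primes $m^2+n^2+1$ in short intervals.

Differencing \eqref{long} gives an asymptotic formula for intervals of length $x(\log x)^{-B}$. Differencing Drappeau's theorem gives one under GRH for $\theta$ sufficiently close to $1$. There has been major recent progress on that hypothesis: the preprint \cite{OAI} gives the zero-free half-plane $\operatorname{Re}s>\frac78$ for Dirichlet $L$-functions, and see also \cite{RH}. Information on zeros does not, however, dispose of the large moduli. We know of no earlier asymptotic formula in short intervals other than those obtained by differencing. In this paper we treat short intervals directly, without using any of these preprints.

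\subsection{Main Results}
For $2\le y\le x$, put
\[
E(x,y)=\sum_{x<p\le x+y}\tau(p-1)-\int_x^{x+y}\Big(C_1+\frac{C_2}{\log t}\Big)\dd t .
\]

\begin{thm}\label{T1}
Fix $\frac{12}{13}<\theta<1$ and $B>0$. Then for $x^\theta\le y\le x$,
\[
E(x,y)\ll_{\theta,B}\frac{y}{(\log x)^B}.
\]
\end{thm}

Shorter intervals are admissible if we allow an exceptional set.

\begin{thm}\label{T2}
Fix $\frac56<\theta<1$ and $B>0$. Then for $X^\theta\le y\le X$,
\[
\frac1X\int_X^{2X}|E(x,y)|\dd x\ll_{\theta,B}\frac{y}{(\log X)^B}.
\]
\end{thm}

For the leading term alone we can go further.

\begin{thm}\label{T3}
Fix $\frac45<\theta<1$. Then as $X\to\infty$, uniformly for $X^\theta\le y\le X$,
\[
\frac1X\int_X^{2X}\Big|\sum_{x<p\le x+y}\tau(p-1)-C_1y\Big|\dd x=o(y).
\]
\end{thm}

\begin{rem}
In the proofs of Theorems \ref{T1} and \ref{T2}, the only step that fails to save a power is the count of primes in progressions to moduli at most $x^{1/100}$. Since $\frac78+\frac1{100}<\frac{12}{13}$, using the half-plane of \cite{OAI} in that step would improve the bound in Theorem \ref{T1} to $O(yx^{-\delta})$ for some $\delta=\delta(\theta)>0$.
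\end{rem}

\begin{rem}
The asymptotic formula should hold for every $\theta>0$, and we are far from proving this. The exponents $\frac{12}{13}$ and $\frac56$ are forced by integers with three large factors of equal size. The exponent $\frac45$ is forced by products of five primes of equal size.
\end{rem}

\subsection{Outline of the Proofs}
We subtract from $\tau$ a truncation of its Ramanujan expansion and call the difference $\Delta$. This has the same purpose as the removal of small conductors in \cite{Dra}. We then show that $\Delta(p-1)$ cancels against weights that vary on the scale $X/T$, where $X/T$ is slightly less than $y$.

Both the Type I and the Type II sums reduce to one estimate for $\Delta$ in progressions, averaged over the modulus (Lemma \ref{avg}). Its proof combines the Voronoi and Kuznetsov formulas as in Meurman \cite{Meu} and Topacogullari \cite{Top}. For a weight supported on one short interval, a closely related bound appears in \cite[Section 3]{Top}. Here we expand the weight into the oscillations $\xi^{i\nu}$ and match each frequency with a unit window of the spectrum. The result is a bound in terms of the $L^2$ norm of the weight, uniform in the level, which serves all three theorems. Its analogue in level one is the mean square estimate of Ivi\'c and Motohashi \cite{IM}.

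In a single interval, the dispersion method needs a factor larger than $T$. For almost all intervals we apply the Cauchy--Schwarz inequality in two ways, to each interval separately and to all intervals at once. When $T<X^{1/5}$ the two ranges overlap, and together they cover every factor between $X^\eta$ and $X^{1/3-\eta}$. To prove Theorem \ref{T3}, we then discard the products of three factors near $X^{1/3}$, following Duke, Friedlander and Iwaniec \cite{DFI}.

\subsection{Structure of the Paper}
Section \ref{S2} extracts the main term and reduces the theorems to Lemma \ref{key}. Section \ref{S3} contains the spectral estimates, which are applied to $\Delta$ in Section \ref{S4}. Section \ref{S5} treats the Type I and Type II sums, and Section \ref{S6} completes the proof of Lemma \ref{key}.

\subsection{Notations}
The following conventions are in force.
\begin{itemize}
\item We write $\e(x)=e^{2\pi ix}$, $S(m,n;c)$ for the Kloosterman sum, $c_d(m)$ for the Ramanujan sum, and $\gamma$ for Euler's constant. The notation $a\sim A$ means $A<a\le 2A$.
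\item The largest divisor of $k$ composed of primes dividing $\ell$ is $(k,\ell^\infty)$. The largest and smallest prime factors of $n$ are $P^+(n)$ and $P^-(n)$, with $P^+(1)=1$.
\item The Mellin transform is $\widehat g(z)=\int_0^\infty g(\xi)\xi^{z-1}\dd\xi$. The norms $\|g\|_1$ and $\|g\|_2$ refer to Lebesgue measure.
\item The parameter $X$ is large and $\eps>0$ is arbitrarily small. We write $X^\eps$ for any factor $X^{O(\eps)}$. A quantity is \emph{negligible} if it is $O(X^{-j})$ for every $j$.
\item A smooth function $F$ is \emph{flat} if it is supported in $[\frac12,2]$ and $F^{(j)}\ll_j X^{j\eps}$ for all $j\ge0$.
\item For $T\ge1$, the class $\W(T)$ consists of the smooth functions $w$ supported on $\xi\asymp X$ with $w^{(j)}\ll_j (T/X)^j$ for all $j\ge 0$. Such a function is \emph{short} if its support lies in an interval of length $O(X/T)$.
\item We fix $0<\eta<10^{-3}$. The letter $\delta$ denotes a positive constant depending only on $\eta$, not always the same one.
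\end{itemize}

\section{Proofs of Theorems \ref{T1}--\ref{T3}: Initial Setup}\label{S2}

\subsection{The Main Term}
Set $R=X^{1/100}$ and define
\[
\tau^\sharp(m)=\sum_{d\le R}\frac{c_d(m)}{d}(\log m+2\gamma-2\log d),\qquad \Delta(m)=\tau(m)-\tau^\sharp(m).
\]
Since $c_d(m)=\sum_{u\mid(d,m)}u\mu(d/u)$, we have
\begin{equation}\label{sharp}
\tau^\sharp(m)=\sum_{u\mid m,\ u\le R}(\lambda_u\log m+\lambda_u'),
\end{equation}
where
\[
\lambda_u=\sum_{j\le R/u}\frac{\mu(j)}j,\qquad \lambda'_u=2\sum_{j\le R/u}\frac{\mu(j)}{j}\big(\gamma-\log (ju)\big).
\]
The prime number theorem gives
\begin{equation}\label{coeff}
|\lambda_u|\log X+|\lambda_u'|\ll 1+\frac{\log X}{\log^2(2R/u)}.
\end{equation}
In particular $\Delta(m)\ll X^\eps$ for $m\asymp X$.

\begin{lem}\label{BV}
Let $B>0$, $X\le x\le2X$ and $X^{4/5}\le y\le X$. Then
\[
\sum_{u\le R}\max_{y'\le y}\Big|\sum_{\substack{x<p\le x+y'\\ p\equiv1\bmod u}}\log p-\frac{y'}{\varphi(u)}\Big|\ll_B\frac y{(\log X)^B}.
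\]
\end{lem}
\begin{proof}
This is a weak form of the Bombieri--Vinogradov theorem in short intervals. See \cite{HI} or \cite{PPS}.
\end{proof}

\begin{lem}\label{main}
Under the hypotheses of Lemma \ref{BV},
\[
E(x,y)=\sum_{x<p\le x+y}\Delta(p-1)+O_B\Big(\frac y{(\log X)^B}\Big).
\]
\end{lem}
\begin{proof}
Insert \eqref{sharp}, and apply Lemma \ref{BV} with partial summation. Using the identity $\sum_{u\mid d}u\mu(d/u)/\varphi(u)=\mu^2(d)/\varphi(d)$, we obtain
\[
\sum_{x<p\le x+y}\tau^\sharp(p-1)=\int_x^{x+y}\sum_{d\le R}\frac{\mu^2(d)}{d\varphi(d)}\,\frac{\log t+2\gamma-2\log d}{\log t}\dd t+O\Big(\frac y{(\log X)^B}\Big).
\]
Completing the sum over $d$ costs $O(y/R)$, and the completed sum equals $C_1+C_2/\log t$.
\end{proof}

\subsection{Reduction to Smooth Weights}
The rest of the work is contained in the next lemma, which is proved in Section \ref{S6}.

\begin{lem}\label{key}
Let $w\in\W(T)$ and $\mathcal S(w)=\sum_p\Delta(p-1)w(p)$.
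\begin{enumerate}
\item[(i)] If $w$ is short and $T\le X^{1/13-\eta}$, then $\mathcal S(w)\ll X^{1-\delta}/T$.
\item[(ii)] If $T\le X^{1/6-3\eta}$, then $\mathcal S(w)\ll X^{1-\delta}$.
\item[(iii)] If $T\le X^{1/5-\eta}$ and $X$ is large in terms of $\eta$, then $\mathcal S(w)\ll\eta^2X$, with an implied constant independent of $\eta$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorems \ref{T1}--\ref{T3}, assuming Lemma \ref{key}]
Take $T=X^{1-\theta+\eta}$, so that $X/T\le yX^{-\eta}$. If $\eta$ is small in terms of $\theta$, then $T$ satisfies the condition in (i), (ii) or (iii) for the respective theorem. By Lemma \ref{main}, it is enough to estimate $D(x)=\sum_{x<p\le x+y}\Delta(p-1)$.

For Theorem \ref{T1}, let $X=x$. A partition of unity writes the indicator function of $(x,x+y]$ as a sum of $O(yT/X)$ short functions in $\W(T)$, plus a bounded function supported within $O(X/T)$ of the endpoints. Part (i) gives $D(x)\ll yX^{-\delta}+yX^{\eps-\eta}$.

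For the other two theorems, write
\[
\int_X^{2X}|D(x)|\dd x=y\sum_p\Delta(p-1)w_0(p),\qquad w_0(\xi)=\frac1y\int_{[\xi-y,\xi]\cap[X,2X]}\operatorname{sgn}D(x)\dd x.
\]
The function $w_0$ is supported in $[X,3X]$, is bounded by $1$, and has Lipschitz constant at most $2/y$. Convolving it with a bump function of width $X/T$ gives $w\in\W(T)$ with $w-w_0\ll X^{-\eta}$. The integral is therefore $y\mathcal S(w)+O(yX^{1+\eps-\eta})$. Part (ii) yields Theorem \ref{T2}. Part (iii) yields Theorem \ref{T3}, because $\eta$ may be taken arbitrarily small.
\end{proof}

\section{Sums of Kloosterman Sums and Spectral Estimates}\label{S3}

Let $q=rs$ with $(r,s)=1$, and let $\chi$ be an even character modulo $v$, where $v\mid r$. We work on $\Gamma_0(q)$ with nebentypus $\chi$. Let $f$ run over orthonormal bases of Maass cusp forms of weight $0$ and of holomorphic cusp forms of each even weight, and over the Eisenstein series $E_{\mathfrak c}(\cdot,\frac12+it)$ at the singular cusps. The measure $\mathrm df$ is counting measure on cusp forms and $\mathrm dt/4\pi$ on Eisenstein series.

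A non-holomorphic $f$ has a spectral parameter $t_f$. We call $f$ \emph{regular} if $t_f$ is real and \emph{exceptional} otherwise. In the exceptional case $t_f$ is purely imaginary and $|t_f|\le\frac14$, by Selberg's theorem. For holomorphic $f$, we let $t_f$ be the weight. We define $\rho_f(n,\mathfrak a)$ by writing the $n$-th Fourier term of $f$ at the cusp $\mathfrak a$ as
\[
\rho_f(n,\mathfrak a)\Big(\frac{\cosh\pi t_f}{|n|}\Big)^{1/2}W_{0,it_f}(4\pi|n|\operatorname{Im}z)\,\e(n\operatorname{Re}z)
\quad\text{or}\quad
\rho_f(n,\mathfrak a)\frac{(4\pi n)^{t_f/2}}{\sqrt{n\,(t_f-1)!}}\,\e(nz),
\]
in the non-holomorphic and holomorphic cases respectively.

Let $\phi\in C_c^\infty(0,\infty)$. For non-holomorphic $f$, put
\[
\phi^+(f)=\frac{2\pi i}{\sinh\pi t_f}\int_0^\infty\big(J_{2it_f}(\xi)-J_{-2it_f}(\xi)\big)\phi(\xi)\frac{\mathrm d\xi}\xi,
\]
and define $\phi^-(f)$ in the same way with $I_{\pm2it_f}$ in place of $J_{\pm 2it_f}$. For holomorphic $f$, put $\phi^+(f)=4i^{t_f}\int_0^\infty J_{t_f-1}(\xi)\phi(\xi)\dd\xi/\xi$ and $\phi^-(f)=0$.

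The first two lemmas go back to Kuznetsov and to Deshouillers and Iwaniec \cite{DI}. We need them with a nebentypus, as in \cite{Dra,Top}.

\begin{lem}\label{Kuz}
With a suitable scaling matrix at the cusp $1/s$, we have for $m,n\ge1$
\[
\sum_{(c,r)=1}\overline\chi(c)\frac{S(m,\pm n\overline r;sc)}{sc\sqrt r}\,\phi\Big(\frac{4\pi\sqrt{mn}}{sc\sqrt r}\Big)=\int\overline{\rho_f(m,\infty)}\,\rho_f(\pm n,1/s)\,\phi^\pm(f)\dd f.
\]
\end{lem}
\begin{proof}
See \cite[Theorem 2.3]{Top} and the formula for the cusps $\infty$ and $1/s$ that follows it.
\end{proof}

\begin{lem}\label{LS}
For $K\ge1$, $N\ge\frac12$, $\mathfrak a\in\{\infty,1/s\}$ and any complex numbers $b_n$,
\begin{equation}\label{ls}
\int_{|t_f|\le K}\Big|\sum_{n\sim N}b_n\rho_f(\pm n,\mathfrak a)\Big|^2\dd f\ll\Big(K^2+\frac{v^{1/2}N^{1+\eps}}q\Big)\sum_{n\sim N}|b_n|^2.
\end{equation}
For $1\le m\le q$ and $Y\ge1$,
\begin{equation}\label{exc}
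\sum_{f\ \mathrm{exceptional}}|\rho_f(m,\infty)|^2\,Y^{4|t_f|}\ll(qY)^\eps\, v\,(q,m)\Big(1+\frac{m^{1/2}Y}q\Big).
\end{equation}
\end{lem}
\begin{proof}
The first bound is \cite[Theorem 2.6]{Top}. The second follows from \cite[Lemma 2.9]{Top} with Selberg's exponent $\frac14$.
\end{proof}

To control the weight in $L^2$, we also need a bound on unit windows of the spectrum.

\begin{lem}\label{window}
For $1\le m\le q$ and $t\ge0$,
\[
\int_{\substack{f\ \mathrm{regular}\\ t\le|t_f|\le t+1}}|\rho_f(m,\infty)|^2\dd f\ll v^{1/2}q^\eps(1+t).
\]
\end{lem}
\begin{proof}
For bounded $t$ this follows from \eqref{ls}, so assume that $t$ is large. Fix a smooth $\psi_0\ge0$, not identically zero and supported in $[2,3]$. Put $\psi(\xi)=\xi^{3/2-it}\psi_0(\xi)$ and
\[
\mathcal P(z)=\sum_{M\in\Gamma_\infty\backslash\Gamma_0(q)}\overline\chi(M)\,\psi(m\operatorname{Im}Mz)\,\e(m\operatorname{Re}Mz).
\]
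For $M\notin\Gamma_\infty$ we have $\operatorname{Im}z\cdot\operatorname{Im}Mz\le q^{-2}$. As $m\le q$, at most one term is nonzero at each point, and so $\langle \mathcal P,\mathcal P\rangle\ll m$. Unfolding gives
\[
\langle f,\mathcal P\rangle=2(m\cosh\pi t_f)^{1/2}\rho_f(m,\infty)\int\psi_0(\xi)\xi^{it}K_{it_f}(2\pi\xi)\frac{\mathrm d\xi}\xi.
\]
For $2\le\xi\le3$ and $t'=|t_f|\in[t,t+1]$, the power series for $K_{it'}$ shows that
\[
K_{it'}(2\pi\xi)=\operatorname{Re}\big(\Gamma(it')(\pi\xi)^{-it'}\big)+O\big(|\Gamma(it')|/t\big).
\]
Now $|\widehat{\psi_0}(i(t-t'))|\gg1$, while $\widehat{\psi_0}(i(t+t'))\ll1/t$. Since $|\Gamma(it')|^2=\pi/(t'\sinh\pi t')$, we get $|\langle f,\mathcal P\rangle|^2\gg m|\rho_f(m,\infty)|^2/t$. Bessel's inequality finishes the proof.
\end{proof}

The last lemma of this section shows that a pure oscillation selects one such window.

\begin{lem}\label{Bessel}
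Let $V$ be a fixed smooth function supported in $[\frac14,4]$. Let $0<\Xi\le1$, $\nu\in\mathbb R$ and $\phi(\xi)=V(\xi/\Xi)(\xi/\Xi)^{-2i\nu}$. Then for every $j\ge0$,
\[
\phi^\pm(f)\ll_j\log(2/\Xi)\times
\begin{cases}
(1+|t_f|)^{-1/2}\big(1+\big||t_f|-|\nu|\big|\big)^{-j}&\text{if $f$ is regular},\\
\Xi^{-2|t_f|}(1+|\nu|)^{-j}&\text{if $f$ is exceptional},\\
t_f^{-j}(1+|\nu|)^{-j}&\text{if $f$ is holomorphic}.
\end{cases}
\]
\end{lem}
\begin{proof}
Let $t=t_f$ be real with $|t|\ge1$. Integrating the power series term by term gives
\[
\int_0^\infty J_{2it}(\xi)\phi(\xi)\frac{\mathrm d\xi}{\xi}=\sum_{n\ge0}\frac{(-1)^n(\Xi/2)^{2n+2it}}{n!\,\Gamma(n+1+2it)}\widehat V(2n+2it-2i\nu),
\]
and the same formula holds for $I_{2it}$ without the sign $(-1)^n$. We have
\[
|\Gamma(n+1+2it)|\ge|\Gamma(1+2it)|\asymp|t|^{1/2}e^{-\pi|t|},\qquad \widehat V(2n+iu)\ll_j16^n(n+1)^j(1+|u|)^{-j}.
\]
The first bound follows in this range.

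For non-holomorphic $f$ with $|t_f|<1$, the power series shows that $(\xi\partial_\xi)^j$ applied to either kernel is $O_j(\xi^{-2|\operatorname{Im}t_f|}\log(8/\xi))$ for $\xi\le4$. For holomorphic $f$ it is $O_j(t_f^{\,j}2^{t_f}/(t_f-1)!)$. In both cases we integrate by parts $j$ times against $\xi^{-2i\nu}$.
\end{proof}

\section{Application of the Spectral Estimates: $\Delta$ in Arithmetic Progressions}\label{S4}

\subsection{A Single Progression}
For $g\in\W(T)$, put
\[
H^+(u)=-2\pi\int g(\xi)Y_0(4\pi\sqrt{u\xi})\dd\xi,\qquad H^-(u)=4\int g(\xi)K_0(4\pi\sqrt{u\xi})\dd\xi.
\]
For every fixed $\sigma>0$, these transforms have the representation
\begin{equation}\label{Mellin}
H^\pm(u)=\frac1{2\pi i}\int_{(\sigma)}\widehat g(1-z)G^\pm(z)u^{-z}\dd z,
\end{equation}
where $G^-(z)=2(2\pi)^{-2z}\Gamma(z)^2$ and $G^+(z)=G^-(z)\cos\pi z$. For $z=\sigma+i\nu$, Stirling's formula and integration by parts give
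\begin{equation}\label{bounds}
G^\pm(z)\ll(1+|\nu|)^{2\sigma-1},\qquad \widehat g(1-z)\ll_j X^{-\sigma}\min\Big(\|g\|_1,\ X\Big(1+\frac{|\nu|}T\Big)^{-j}\Big).
\end{equation}

\begin{lem}\label{Vor}
Let $g\in\W(T)$, and let $Q\ge1$ be an integer with $QRT\le X^{99/100}$. Then up to a negligible error,
\[
\sum_{m\equiv m_0\bmod Q}\Delta(m)g(m)=\frac1Q\sum_{d\mid Q}\sum_\pm\sum_{n\ge1}\tau(n)\frac{S(m_0,\pm n;d)}dH^\pm\Big(\frac n{d^2}\Big)+O\Big(X^\eps\frac{(m_0,Q)\|g\|_1}{QR}\Big).
\]
The terms with $n>d^2T^2X^{\eps-1}$ contribute negligibly.
\end{lem}
\begin{proof}
Let $g_d(\xi)=g(\xi)(\log\xi+2\gamma-2\log d)$. By the Voronoi formula \cite[Theorem 2.1]{Top}, the sum of $\tau(m)g(m)$ over the progression equals the displayed sum of Kloosterman sums plus
\begin{equation}\label{vmain}
\frac1Q\sum_{d\mid Q}\frac{c_d(m_0)}d\int g_d(\xi)\dd\xi.
\end{equation}
For $d\le R$ and $(a,d)=1$, Poisson summation gives
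\[
\sum_{m\equiv m_0\bmod Q}\e\Big(\frac{am}d\Big)g_d(m)=\frac1Q\sum_{j\in\mathbb Z}\e\Big(\frac{jm_0}Q\Big)\int g_d(\xi)\,\e\Big(\Big(\frac ad-\frac jQ\Big)\xi\Big)\dd\xi.
\]
Each nonzero frequency has size at least $1/(QR)\ge X^{1/100}T/X$, so these terms are negligible. The zero frequency occurs exactly when $d\mid Q$. Thus the sum of $\tau^\sharp(m)g(m)$ reproduces the terms $d\le R$ of \eqref{vmain}. The terms $d>R$ give the error term, since $|c_d(m_0)|\le(m_0,Q)$.

Finally, \eqref{Mellin} and \eqref{bounds} give $H^\pm(u)\ll_\sigma X(T^2/uX)^\sigma$ for every $\sigma>0$. This proves the last assertion.
\end{proof}

\subsection{Averaging over the Modulus}

\begin{lem}\label{avg}
Let $k,\ell\ge1$ be integers, let $e_0\in\{0,1\}$, and put $h=e_0k-\ell$ and $v_0=(k,\ell^\infty)$. Suppose that either $(e_0,\ell)=(0,1)$, or $e_0=1$ and $0<|h|\le\ell$. Suppose also that
\[
kU^2\ll\ell X,\qquad k^2\ell\ll X,\qquad k\ell T^2\ll X^{9/10}.
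\]
Let $F$ be flat and $g\in\W(T)$. Then for an absolute constant $\kappa$, and up to a negligible error,
\begin{multline}\label{avgbound}
\sum_{(u,\ell)=1}F\Big(\frac uU\Big)\sum_{\substack{b\\ \ell b\equiv e_0\bmod u}}\Delta(kb-1)g(kb-1)\\
\ll X^\eps v_0^\kappa\bigg\{\frac{\|g\|_1}k\Big(\frac1R+\Big(\frac{k^2\ell}X\Big)^{1/4}\Big)+\ell^{1/2}T\|g\|_2\bigg\}.
\end{multline}
\end{lem}

\begin{proof}
In this proof, $\lesssim$ denotes an inequality up to a factor $X^\eps v_0^{O(1)}$ and a negligible error.

\emph{Step 1: Voronoi summation.}
For each $u$, the integer $m=kb-1$ runs over a class $m_0$ modulo $ku$, where
\begin{equation}\label{m0}
m_0\equiv-1\bmod k,\qquad \ell m_0\equiv h\bmod ku.
\end{equation}
In particular $(m_0,ku)$ divides $(u,h)$. Since $kURT\ll(k\ell T^2X)^{1/2}R\ll X^{96/100}$, Lemma \ref{Vor} applies with $Q=ku$. Its error terms contribute
\begin{equation}\label{tail}
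\ll X^\eps\frac{\|g\|_1}{kR}\sum_{u\le 2U}\frac{(u,h)}u\ll X^\eps\frac{\|g\|_1}{kR}.
\end{equation}

The pairs $(u,d)$ with $d\mid ku$ can be written uniquely as $u=jc$ and $d=s_0c$, with $s_0\mid k$ and $(j,s_0)=1$. Put $F_1(\xi)=F(\xi)/\xi$ and $C=U/j$. What remains is
\begin{equation}\label{dual}
\frac1{kU}\sum_{s_0\mid k}\ \sum_{\substack{j\le2U\\(j,s_0\ell)=1}}\ \sum_\pm\sum_N\mathcal K,
\end{equation}
where $N\ge\frac12$ runs over powers of $2$ and
\[
\mathcal K=\sum_{n\sim N}\tau(n)\sum_{(c,\ell)=1}F_1\Big(\frac cC\Big)\frac{S(m_0,\pm n;s_0c)}{s_0c}H^\pm\Big(\frac n{s_0^2c^2}\Big).
\]
Let $Z=\sqrt{NX}/(s_0C)$. By Lemma \ref{Vor}, we may assume that $Z\ll TX^\eps$. We shall prove that
\begin{equation}\label{goal}
\mathcal K\lesssim\ell^{1/2}kC\Big(T\|g\|_2+\frac{\|g\|_1}{X^{1/2}}\Big(\frac X{k^2\ell}\Big)^{1/4}\Big).
\end{equation}
Inserting this into \eqref{dual} gives \eqref{avgbound}.

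\emph{Step 2: The common factor.}
We remove the primes shared by $k$ and $\ell$ as in \cite{Top}, using a device of Blomer and Mili\'cevi\'c \cite{BM}. Write $s_0=vs$ with $v=(s_0,\ell^\infty)\le v_0$, and put $r=\ell v^2$. By \eqref{m0} and twisted multiplicativity,
\[
S(m_0,\pm n;s_0c)=S(-\overline{sc},\pm n\overline{sc};v)\,S(h,\pm n\overline r;sc).
\]
The first factor is an even function of $c\in(\mathbb Z/v\mathbb Z)^\times$. It is therefore a linear combination of the $\overline\chi(c)$, over even characters $\chi$ modulo $v$, with coefficients of size at most $v$ that are independent of $c$. In the second factor we may replace $h$ by $|h|$, changing the sign of $n$ if necessary. The level $q=rs=\ell vs_0$ satisfies
\begin{equation}\label{level}
|h|\le q,\qquad (q,h)\le v_0^3,\qquad \frac Nq\le\frac{Z^2s_0C^2}{\ell X}\ll Z^2.
\end{equation}

\emph{Step 3: The Kuznetsov formula.}
Put
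\[
\xi=\frac{4\pi\sqrt{n|h|}}{sc\sqrt r},\qquad \Xi=\frac{4\pi\sqrt{N|h|}}{sC\sqrt r}=4\pi Z\Big(\frac{|h|}{\ell X}\Big)^{1/2}.
\]
Then $\Xi\le1$, and $\xi/\Xi\in[\frac12,3]$ in every nonzero term. Insert a factor $V(\xi/\Xi)$, where $V$ is smooth, equals $1$ on $[\frac12,3]$, and is supported in $[\frac14,4]$. We separate $n$ from $\xi$ by writing
\[
F_1\Big(\frac cC\Big)=\frac1{2\pi}\int\widehat{F_1}(i\vartheta)\Big(\frac nN\Big)^{-i\vartheta/2}\Big(\frac\xi\Xi\Big)^{i\vartheta}\dd\vartheta.
\]
This integral may be truncated at $|\vartheta|\le X^\eps$. Since $\sqrt r/v=\ell^{1/2}$, Lemma \ref{Kuz} shows that for some such $\vartheta$, some $\chi$, some sign and some $b_n\ll\tau(n)$,
\begin{equation}\label{spec}
\mathcal K\lesssim\ell^{1/2}\int|\rho_f(|h|,\infty)|\,|\mathcal L(f)|\,|\phi^\pm(f)|\dd f,\qquad \mathcal L(f)=\sum_{n\sim N}b_n\rho_f(\pm n,1/s).
\end{equation}
By \eqref{Mellin}, the test function is
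\begin{equation}\label{phi}
\phi(\xi)=\frac1{2\pi i}\int_{(\sigma)}\widehat g(1-z)G(z)\Big(\frac X{Z^2}\Big)^zV\Big(\frac\xi\Xi\Big)\Big(\frac\xi\Xi\Big)^{i\vartheta-2z}\dd z,
\end{equation}
where $G$ is one of $G^\pm$. From \eqref{ls} and \eqref{level}, we have for $K\ge1$
\begin{equation}\label{Lf}
\Big(\int_{|t_f|\le K}|\mathcal L(f)|^2\dd f\Big)^{1/2}\lesssim(K+Z)N^{1/2}=(K+Z)\frac{Zs_0C}{X^{1/2}}.
\end{equation}

\emph{Step 4: The regular and holomorphic spectrum.}
Take $\sigma=\frac12$ in \eqref{phi}. For regular $f$, Lemma \ref{Bessel} and the Cauchy--Schwarz inequality give, for every fixed $J\ge2$,
\[
|\phi^\pm(f)|^2\ll\frac{X^{1+\eps}}{Z^2(1+|t_f|)}\int\frac{|\widehat g(\frac12-i\nu)|^2}{\big(1+\big||t_f|-|\nu-\vartheta/2|\big|\big)^J}\dd\nu.
\]
By \eqref{bounds} and \eqref{ls}, the range $|t_f|>TX^\eps$ contributes negligibly to \eqref{spec}. Summing Lemma \ref{window} over unit windows and applying Plancherel's theorem, we find that
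\[
\int_{f\ \mathrm{regular}}|\rho_f(|h|,\infty)|^2|\phi^\pm(f)|^2\dd f\lesssim\frac X{Z^2}\int|\widehat g(\tfrac12-i\nu)|^2\dd\nu\ll\frac X{Z^2}\|g\|_2^2.
\]
Combine this with \eqref{Lf} for $K=TX^\eps$. The regular spectrum then contributes $\lesssim s_0CT\|g\|_2$ to the integral in \eqref{spec}.

For holomorphic $f$, Lemma \ref{Bessel} gives $\phi^\pm(f)\ll X^{1/2+\eps}Z^{-1}\|g\|_2\,t_f^{-10}$. Applying \eqref{ls} and \eqref{Lf} in dyadic ranges of the weight, we obtain the same bound. Both contributions are acceptable for \eqref{goal}.

\emph{Step 5: The exceptional spectrum.}
Take $\sigma=\eps$ if $Z\le1$ and $\sigma=1$ if $Z>1$. By \eqref{bounds} and Lemma \ref{Bessel},
\[
\phi^\pm(f)\ll X^\eps\|g\|_1\min(1,Z^{-2})\,\Xi^{-2|t_f|}.
\]
We apply the Cauchy--Schwarz inequality, \eqref{Lf} with $K=1$, and \eqref{exc} with $Y=1/\Xi$. As $|h|^{1/2}/(q\Xi)\ll X^{1/2}/(Zs_0\ell^{1/2})$, the contribution to the integral in \eqref{spec} is
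\[
\lesssim\frac{s_0C\|g\|_1}{X^{1/2}}\min(Z,1)\Big(1+\frac{X^{1/2}}{Zs_0\ell^{1/2}}\Big)^{1/2}\ll\frac{kC\|g\|_1}{X^{1/2}}\Big(\frac X{k^2\ell}\Big)^{1/4}.
\]
The last step uses $s_0\le k$ and $k^2\ell\ll X$. This proves \eqref{goal}.
\end{proof}

\section{Type I Sums and the Dispersion Method}\label{S5}

\subsection{Type I sums}
We allow two smooth variables. A sum with only one is included, by taking $N_1=1$ and $V_1(1)=1$.

\begin{lem}\label{I}
Let $T\le X^{1/5}$ and $w\in\W(T)$. Let $V_1,V_2$ be flat, let $N_1,N_2>0$, and put
\[
\mathcal T_{\mathrm I}(k)=\sum_{n_1,n_2}V_1\Big(\frac{n_1}{N_1}\Big)V_2\Big(\frac{n_2}{N_2}\Big)\Delta(kn_1n_2-1)w(kn_1n_2).
\]
\begin{enumerate}
\item[(a)] If $w$ is short and $k\ll X^{1/2-\eta}T^{-3/2}$, then $\mathcal T_{\mathrm I}(k)\ll X^{1-\delta}/(kT)$.
\item[(b)] If $k\ll X^{1/2-\eta}T^{-1}$, then $\mathcal T_{\mathrm I}(k)\ll X^{1-\delta}/k$.
\end{enumerate}
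\end{lem}
\begin{proof}
We may assume that $N_1\le N_2$ and $kN_1N_2\asymp X$, so that $kN_1^2\ll X$. Put $u=n_1$ and $b=n_1n_2$, and apply Mellin inversion to $V_2(b/(uN_2))$. This leads to the sum in Lemma \ref{avg} with $(e_0,\ell)=(0,1)$, $U=N_1$ and
\[
F(\xi)=V_1(\xi)\xi^{i\vartheta},\qquad g(\xi)=w(\xi+1)(\xi+1)^{-i\vartheta}\in\W(TX^\eps),
\]
where $|\vartheta|\le X^\eps$. The hypotheses hold because $kT^2\ll X^{7/10}$. Hence, up to a negligible error,
\[
\mathcal T_{\mathrm I}(k)\ll X^\eps\Big(\frac{\|w\|_1}kX^{-\eta/2}+T\|w\|_2\Big).
\]
Both $\|w\|_1$ and $\|w\|_2^2$ are $O(X/T)$ in case (a) and $O(X)$ in case (b). The two bounds follow.
\end{proof}

\subsection{The Dispersion Estimate}
As in \cite{Pit}, the Cauchy--Schwarz inequality will lead to the correlations
\[
\mathcal C(a_1,a_2;g)=\sum_b\Delta(a_1b-1)\Delta(a_2b-1)g(a_1b).
\]

\begin{lem}\label{disp}
Suppose that $A^3\ll X$, $A^2T^2\ll X^{4/5}$ and $A\ll L\ll X$. For $a_1,a_2\sim A$, let $g_{a_1,a_2}\in\W(T)$ be supported in an interval of length $O(L)$, and suppose that $g_{a_1,a_2}=0$ when $|a_1-a_2|>H$. Then
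\[
\sum_{a_1,a_2\sim A}|\mathcal C(a_1,a_2;g_{a_1,a_2})|\ll X^\eps L\big(1+H\mathcal E^{1/(\kappa+1)}\big),\qquad \mathcal E=\frac1R+\Big(\frac{A^3}X\Big)^{1/4}+\Big(\frac{A^3T^2}L\Big)^{1/2}.
\]
\end{lem}
\begin{proof}
Trivially $\mathcal C\ll X^\eps L/A$ for each pair. This handles the diagonal $a_1=a_2$ and lets us assume that $\mathcal E\le1$. For $h=a_1-a_2\ne0$ and $v_0=(a_1,a_2^\infty)$, we claim that
\begin{equation}\label{corr}
\mathcal C(a_1,a_2;g_{a_1,a_2})\ll X^\eps v_0^\kappa\,\mathcal EL/A.
\end{equation}

Split $\Delta(a_2b-1)$ into its two parts. For $\tau$ we use the identity
\[
\tau(m)=2\sum_{u\mid m}\Omega\Big(\frac u{\sqrt m}\Big),
\]
where $\Omega$ is smooth, vanishes on $[2,\infty)$, and satisfies $\Omega(\xi)+\Omega(1/\xi)=1$. Localize smoothly to $u\asymp U\ll X^{1/2}$. On this range $\Omega(u/\sqrt m)$ agrees with a compactly supported function of $(u/U)(m/X)^{-1/2}$ with bounded derivatives, so Mellin inversion separates $u$ from $m=a_2b-1$. We arrive at the sum in Lemma \ref{avg} with $(k,\ell,e_0)=(a_1,a_2,1)$ and a weight $g\in\W(TX^\eps)$ for which $\|g\|_1+\|g\|_2^2\ll L$. This part therefore satisfies \eqref{corr}.

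For $\tau^\sharp$ we use \eqref{sharp}, and apply Lemma \ref{Vor} with $Q=a_1u$ for each $u\le R$ coprime to $a_2$. Since $Q^2T^2\ll X^{41/50}$, the whole sum of Kloosterman sums is negligible. The error terms are estimated as in \eqref{tail}. This proves \eqref{corr}.

Observe now that $v_0=(a_1,h^\infty)$. There are $O(X^\eps)$ integers up to $X$ composed of primes dividing $h$. For fixed $h$ and $V_0\ge1$, it follows that $v_0>V_0$ for at most $O(X^\eps A/V_0)$ values of $a_1$. We use the trivial bound for these and \eqref{corr} for the others. The off-diagonal terms thus contribute $\ll X^\eps HL(V_0^{-1}+V_0^\kappa\mathcal E)$, and we choose $V_0=\mathcal E^{-1/(\kappa+1)}$.
\end{proof}

\subsection{Type II sums}

\begin{lem}\label{II}
Let $w\in\W(T)$ and $\alpha_a,\beta_b\ll X^\eps$, and put
\[
\mathcal T_{\mathrm{II}}(w)=\sum_{a\sim A}\sum_b\alpha_a\beta_b\Delta(ab-1)w(ab).
\]
\begin{enumerate}
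\item[(a)] If $w$ is short and $TX^\eta\ll A\ll X^{1/3-\eta}/T$, then $\mathcal T_{\mathrm{II}}(w)\ll X^{1-\delta}/T$.
\item[(b)] If $T\le X^{1/5-\eta}$ and $X^\eta\ll A\ll X^{1/3-\eta}$, then $\mathcal T_{\mathrm{II}}(w)\ll X^{1-\delta}$.
\end{enumerate}
\end{lem}
\begin{proof}
The Cauchy--Schwarz inequality in $b$ gives
\begin{equation}\label{CS}
|\mathcal T_{\mathrm{II}}(w)|^2\ll\frac{X^{1+\eps}}A\sum_{a_1,a_2\sim A}\alpha_{a_1}\overline{\alpha_{a_2}}\,\mathcal C(a_1,a_2;g_{a_1,a_2}),\qquad g_{a_1,a_2}(\xi)=w(\xi)\overline{w(a_2\xi/a_1)}.
\end{equation}
For (a), we apply Lemma \ref{disp} with $L=X/T$ and $H\asymp A/T$. Here $A^3T^2/L\ll X^{-3\eta}$, so
\[
|\mathcal T_{\mathrm{II}}(w)|^2\ll X^\eps\Big(\frac XT\Big)^2\Big(\frac TA+X^{-\delta}\Big),
\]
as required.

For (b), suppose first that $A\le TX^\eta$. Then $A\le X^{1/5}$ and $A^3T^2\le X^{1-2\eta}$. Lemma \ref{disp} with $L=X$ and $H=A$ gives $|\mathcal T_{\mathrm{II}}(w)|^2\ll X^{2+\eps}(A^{-1}+X^{-\delta})$, which is enough.

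Suppose next that $A>TX^\eta$. In this range we localize before applying \eqref{CS}. Put $T_1=TX^{\eta/2}$, fix a smooth real function $\psi$ supported in $[-1,1]$ with integral $1$, and let $w_x(\xi)=\psi(T_1\log(\xi/x))$. Then
\[
w(\xi)=T_1\int w(x)w_x(\xi)\frac{\mathrm dx}x+O(X^{-\eta/2}),
\]
and the error vanishes unless $\xi\asymp X$. Choose $W\in\W(1)$ with $W\ge|w|$. We obtain
\begin{equation}\label{loc}
|\mathcal T_{\mathrm{II}}(w)|^2\ll T_1^2\int W(x)|\mathcal T_{\mathrm{II}}(w_x)|^2\frac{\mathrm dx}x+X^{2-\eta+\eps}.
\end{equation}
Apply \eqref{CS} to each $w_x$, and integrate over $x$ before taking absolute values. The weight attached to the pair $(a_1,a_2)$ becomes $T_1^{-1}g^*_{a_1,a_2}$, where
\[
g^*_{a_1,a_2}(\xi)=\int W(\xi e^{-t/T_1})\,\psi(t)\,\psi\Big(t+T_1\log\frac{a_2}{a_1}\Big)\dd t.
\]
This function lies in $\W(1)$, and it vanishes unless $|a_1-a_2|\ll A/T_1$. We may therefore use Lemma \ref{disp} with $1$ in place of $T$, $L=X$ and $H\asymp A/T_1$. The first term in \eqref{loc} is then $\ll X^{2+\eps}(T_1/A+X^{-\delta})$. Since $T_1/A\le X^{-\eta/2}$, part (b) follows.
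\end{proof}

\section{Proof of Lemma \ref{key}: Final Details}\label{S6}

Fix a smooth $V\ge0$ supported in $[\frac12,2]$ such that $\sum_NV(n/N)=1$ for $n\ge1$, where $N$ runs over $1,2,4,\dots$. Higher prime powers contribute $O(X^{1/2+\eps})$ to the sums below and may be ignored.

\subsection{Proof of part (i)}
Replacing $w(\xi)$ by $w(\xi)\log X/\log\xi$, it suffices to bound $\sum_n\Lambda(n)\Delta(n-1)w(n)$. For a suitable $M\asymp X^{1/5}$, Heath-Brown's identity \cite{HB} gives
\[
\Lambda(n)=\sum_{j=1}^5(-1)^{j-1}\binom5j\sum_{\substack{m_1\cdots m_jn_1\cdots n_j=n\\ m_1,\dots,m_j\le M}}\mu(m_1)\cdots\mu(m_j)\log n_1
\]
on the support of $w$. We localize each variable with $V$. This produces $O(X^\eps)$ sums, and in each the product of the dyadic sizes is $\asymp X$. Put
\[
D_1=TX^\eta\le X^{1/13},\qquad D_2=X^{1/3-\eta}/T\ge X^{10/39}.
\]
If some subproduct of the sizes lies in $[D_1,D_2]$, then Lemma \ref{II}(a) applies.

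Suppose that none does. Since $D_1^2<D_2$, the sizes not exceeding $D_2$ have product $D<D_1$. As $\frac{10}{39}>\frac14$, there are one, two or three other variables. All of them are among the $n_i$, so they carry flat weights, up to a factor $\log X$.

If there are at most two such variables, let $k$ be the product of the small variables. If there are three, include in $k$ the one of smallest dyadic size as well. In either case
\[
k\ll D\Big(\frac XD\Big)^{1/3}\le X^{1/3}D_1^{2/3}\le X^{5/13}\le X^{1/2-\eta}T^{-3/2}.
\]
Lemma \ref{I}(a), summed over $k$ with coefficients $O(X^\eps)$, completes the proof of (i). \qed

\subsection{Sifted Type I sums}
Let $P$ be the product of the primes below $X^{1/10}$, and let $\mathfrak s(n)$ be the indicator function of $(n,P)=1$. The following lemma is a standard step in Harman's sieve \cite{Har}.

\begin{lem}\label{sift}
Let $T\le X^{1/5-\eta}$, $w\in\W(T)$, $K\ll X^{1/2-3\eta}/T$ and $\alpha_k\ll X^\eps$. Then for all $N_1,N_2\ge1$,
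\[
\sum_{k\le K}\alpha_k\sum_{n_1,n_2}\mathfrak s(n_1)\mathfrak s(n_2)V\Big(\frac{n_1}{N_1}\Big)V\Big(\frac{n_2}{N_2}\Big)\Delta(kn_1n_2-1)w(kn_1n_2)\ll X^{1-\delta}.
\]
\end{lem}
\begin{proof}
Write $\mathfrak s(n_i)=\sum_{d_i\mid(n_i,P)}\mu(d_i)$. The terms with $d_1,d_2\le X^\eta$ are covered by Lemma \ref{I}(b), with $kd_1d_2$ in place of $k$ and $N_i/d_i$ in place of $N_i$.

It remains to treat the terms with $d_1>X^\eta$, and those with $d_1\le X^\eta<d_2$. The two cases are alike, so consider the first. Multiply the prime factors of $d_1$ in decreasing order until the product exceeds $X^\eta$. This gives a unique factorization $d_1=ad'$ with
\[
a\mid P,\qquad d'\mid P,\qquad X^\eta<a\le X^\eta P^-(a),\qquad P^+(d')<P^-(a).
\]
We detect the last condition by the integral
\[
\int_0^1\e\big(t(P^-(a)-P^+(d'))\big)\sum_{1\le j\le X^{1/10}}\e(-tj)\dd t,
\]
in which the sum over $j$ has $L^1$ norm $O(\log X)$. Mellin inversion separates $a$ from the other variables in $V(n_1/N_1)$. We are left with Type II sums in which $X^\eta<a\le X^{1/10+\eta}$, and Lemma \ref{II}(b) applies.
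\end{proof}

\subsection{Proof of parts (ii) and (iii)}
Take the logarithm of the Euler product $\sum_n\mathfrak s(n)n^{-z}$ and compare coefficients. This gives Linnik's identity \cite{Lin} in the form
\[
\mathfrak s(n)\frac{\Lambda(n)}{\log n}=\sum_{j=1}^{10}\frac{(-1)^{j-1}}j\sum_{\substack{n_1\cdots n_j=n\\ n_1,\dots,n_j>1}}\mathfrak s(n_1)\cdots\mathfrak s(n_j)\qquad(n\asymp X).
\]
Every $n_i$ in a nonzero term is at least $X^{1/10}$. Localize the variables with the weights $V(n_i/N_i)$. If some $N_i\le X^{1/3-\eta}$, then Lemma \ref{II}(b) applies. Otherwise $j\le3$, and the cases $j=1,2$ follow from Lemma \ref{sift} with $K=1$. Hence for $T\le X^{1/5-\eta}$,
\begin{equation}\label{three}
\mathcal S(w)=\tfrac13\mathcal S_3(w)+O(X^{1-\delta}),\qquad \mathcal S_3(w)=\sum_n\mathfrak t(n)\Delta(n-1)w(n),
\end{equation}
where
\[
\mathfrak t(n)=\sum_{N_1,N_2,N_3>X^{1/3-\eta}}\ \sum_{n_1n_2n_3=n}\ \prod_{i=1}^3\mathfrak s(n_i)V\Big(\frac{n_i}{N_i}\Big)\ge0.
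\]

In each dyadic box the smallest variable is $\ll X^{1/3}$. Taking it as $k$ in Lemma \ref{sift}, we find that
\begin{equation}\label{S3bound}
\mathcal S_3(w)\ll X^{1-\delta}\qquad\text{when } T\le X^{1/6-3\eta}.
\end{equation}
This proves (ii).

For (iii), choose $W\in\W(1)$ with $W\ge|w|$. Since $\tau\ge0$, we have $|\Delta|\le\Delta+2|\tau^\sharp|$. Therefore
\[
|\mathcal S_3(w)|\le\mathcal S_3(W)+2\sum_n\mathfrak t(n)|\tau^\sharp(n-1)|W(n).
\]
The first term is $O(X^{1-\delta})$, by \eqref{S3bound} with $T=1$.

In the second term, each $n_i$ satisfies $X^{1/3-\eta}\ll n_i\ll X^{1/3+2\eta}$. Fix $n_1$, $n_2$ and $u\le R$. By an upper bound sieve, the number of $n_3\ll X/(n_1n_2)$ with $(n_3,P)=1$ and $n_1n_2n_3\equiv1\bmod u$ is
\[
\ll\frac X{n_1n_2\,\varphi(u)\log X}.
\]
The same sieve shows that the sum of $\mathfrak s(n_i)/n_i$ over the range of $n_i$ is $O(\eta+1/\log X)$. By \eqref{sharp} and \eqref{coeff}, the second term is thus
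\[
\ll\frac X{\log X}\Big(\eta+\frac1{\log X}\Big)^2\sum_{u\le R}\frac1{\varphi(u)}\Big(1+\frac{\log X}{\log^2(2R/u)}\Big)\ll X\Big(\eta+\frac1{\log X}\Big)^2,
\]
where we used $\sum_{u\sim U}1/\varphi(u)\ll1$. The implied constants here do not depend on $\eta$. Together with \eqref{three}, this proves (iii). \qed

\end{document}
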